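\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\noindent{\sl Proof:}\enspace}{\quad$\Box$\medbreak}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\tr{{\rm Tr}}
\def\id{{\rm id}}
\def\eps{\varepsilon}
\def\nul{{\rm null}}
\def\sC{\mathcal{C}}
\def\sG{\mathcal{G}}
\def\sH{\mathcal{H}}
\def\sL{\mathcal{L}}
\def\sN{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Parity learning with quantum memory and several passes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a quantum algorithm that learns an $n$-bit parity in $q$ passes over a stream of random examples needs $\Omega(n^2/q^2)$ qubits of memory or $2^{\Omega(n/q)}$ examples. For constant $q$, both the memory bound and the exponent are optimal up to constant factors. Bounds of this kind were known for one pass, and for classical memory. The proof is an induction on the number of passes. It uses a counting lemma for averages of matrix-valued functions over affine subspaces, in which the dimension of the matrices appears only once.
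\end{abstract}

\section{Introduction}

This paper is about the memory needed to solve random linear equations over $\F_2$. A secret $x\in\F_2^n$ is chosen uniformly, and a learner reads the {\em examples}
$$z_t=(a_t,\ip{a_t}{x}),\qquad 1\le t\le T,$$
where the $a_t\in\F_2^n$ are independent and uniform. For comparison we also use {\em null examples}, which are independent and uniform in $\F_2^n\times\F_2$.

A {\em $q$-pass learner with $S$ qubits} has a {\em head} of $S$ qubits and a {\em controller}, whose quantum memory is finite but as large as we please. In pass $i$ the head travels along the stream, and at position $t$ it undergoes an arbitrary quantum channel $\sN_{i,t,z_t}$. The examples and their order are the same in every pass. Before each pass, and after the last one, the controller applies an arbitrary channel to its own memory and the head together. We write $\omega_x$ for its output state when the secret is $x$, and $\omega_\nul$ for its output state on null examples. An ordinary streaming algorithm with $S$ bits or qubits is a special case. Our main result is the following.

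\begin{theorem}[proven in Section~\ref{sec:main}]\label{thm:main}
Let $n,q,S,T$ be positive integers with
$$q\le\frac{n}{1000},\qquad S\le\frac{n^2}{1000\,q^2},\qquad T\le 2^{n/(100q)}.$$
For every $q$-pass learner with $S$ qubits and every family of matrices $0\preceq W(x)\preceq I$,
\begin{equation}\label{eq:main}
\E_x\tr(W(x)\,\omega_x)\le 2^{9+16qS/n}\,\E_x\tr(W(x)\,\omega_\nul)+2^{-n/16}.
\end{equation}
In particular, the learner outputs $x$ with probability at most $2^{-n/17}$.
\end{theorem}

For constant $q$, a quantum learner therefore needs $\Omega(n^2)$ qubits or $2^{\Omega(n)}$ examples. Gaussian elimination and exhaustive search show that neither alternative can be improved. The exponent $qS/n$ in (\ref{eq:main}) also has the right order, since the head can bring $\lfloor S/(n+1)\rfloor$ new examples to the controller in each pass.

Raz \cite{Raz} proved the quadratic memory bound for classical one-pass learners, as conjectured by Steinhardt, Valiant and Wager \cite{SVW}. His theorem has been extended in two directions. The first allows more passes. Garg, Raz and Tal \cite{GRT} gave a bound for two passes. Lyu, Tal, Wu and Yang \cite{LTWY} obtained the quadratic bound for any constant $q$, with a loss that is doubly exponential in $q$. They asked whether $n^{o(1)}$ passes suffice to learn with $n^{2-\Omega(1)}$ memory and $2^{n^{1-\Omega(1)}}$ examples. For classical memory this was recently settled in \cite{Passes}, where memory of order $n^2/q$ is shown to be necessary even with $2^{\Omega(n)}$ examples.

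The second direction allows quantum memory. Liu, Raz and Zhan \cite{LRZ} treated one pass with $cn^2$ bits and $cn$ qubits, and left the fully quantum case open. The recent paper \cite{OnePass} proves the one-pass bound for $cn^2$ qubits, so we claim nothing new for $q=1$. We know of no earlier result that covers quantum memory and exponentially many examples even for two passes. Theorem~\ref{thm:main} does so for every constant number of passes. It also answers the question of \cite{LTWY} in the negative for quantum learners.

The multi-pass arguments of \cite{GRT,LTWY} stop the computation when the memory becomes too informative about $x$. Such stopping rules have no direct quantum analogue; \cite{LRZ} describes the obstacles. We leave the computation untouched and prove matrix inequalities for the final test, evolved backwards in time. Several ideas come from earlier work. The use of affine subspaces, and of the dimension of an intersection as a measure of progress, is due to Raz \cite{Raz}. Running the passes side by side comes from \cite{GRT}, and induction on their number from \cite{LTWY}. Counters for rare events appear in \cite{LRZ,LTWY}.

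The proof needs a substitute for the union bound over memory states. For a matrix-valued function $F$ on $\F_2^n$ and an affine subspace $u$, let $F[u]$ be the average of $F$ over $u$. Given $0<\kappa<1$, call $u$ {\em $\kappa$-critical} for $F$ if
$$\|F[u]\|>1\quad\mbox{and}\quad\|F[v]\|\le1-\kappa\ \mbox{ for every affine subspace }v\supset u,\ v\ne u.$$

\begin{lemma}[proven in Section~\ref{sec:count}]\label{lem:count}
Let $F$ take values in the $m\times m$ matrices, with $0\preceq F(x)\preceq MI$ for all $x$. For $k\ge1$, the number of $\kappa$-critical subspaces of codimension $k$ is at most
$$m\left(\frac{2^{k+2}M^2}{\kappa^2}\right)^k.$$
\end{lemma}

What matters is that the bound does not involve $n$ and contains $m$ rather than $m^k$. We obtain it by estimating a trace one factor at a time, which is the principle behind the operator Chernoff bounds of Ahlswede and Winter \cite{AW} and Oliveira \cite{Oli}.

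One question remains open. When $q$ grows, Theorem~\ref{thm:main} falls short of the classical bound of \cite{Passes} by a factor $q$, both in the memory and in the exponent of $T$. Does every quantum learner need $\Omega(n^2/q)$ qubits or $2^{\Omega(n)}$ examples? Section~\ref{sec:remarks} explains where our argument loses these factors.

\section{Preliminaries}

All spaces are finite-dimensional and $\log$ is in base $2$. We write $\|X\|$ for the operator norm, $\|X\|_2=\tr(XX^*)^{1/2}$ for the Hilbert--Schmidt norm, and $X\preceq Y$ when $Y-X$ is positive semidefinite.

\subsection{Matrix inequalities}

Douglas' lemma \cite{Douglas} states that if $XX^*\preceq YY^*$, then $X=Y\Gamma$ for some $\Gamma$ with $\|\Gamma\|\le1$. It has the following consequence.

\begin{proposition}\label{prop:split}
Suppose that $A,R,B\succeq0$ and $A\preceq R+B$. Then there is a matrix $0\preceq\widehat A\preceq R$ such that, for all $\eta>0$,
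$$A\preceq(1+\eta)\widehat A+(1+\eta^{-1})B\quad\mbox{and}\quad\widehat A\preceq(1+\eta)A+(1+\eta^{-1})B.$$
\end{proposition}
\begin{proof}
Apply Douglas' lemma to $X=A^{1/2}$ and the block row $Y=(R^{1/2}\ \ B^{1/2})$. This gives $A^{1/2}=X_1+X_2$ with $X_1X_1^*\preceq R$ and $X_2X_2^*\preceq B$. Set $\widehat A=X_1X_1^*$. The two claims are the inequality
$$(X+Y)(X+Y)^*\preceq(1+\eta)XX^*+(1+\eta^{-1})YY^*$$
for the pairs $(X_1,X_2)$ and $(A^{1/2},-X_2)$.
\end{proof}

\subsection{Channels and purifications}

A channel $\Phi$ is a completely positive trace-preserving map. Its adjoint $\Phi^*$ preserves the order $\preceq$ and satisfies $\Phi^*(I)=I$.

Let $\psi\in\sH\otimes E$ be a unit vector with marginal $\sigma$ on $\sH$. Then:
\begin{equation}\label{eq:steer}
\mbox{if }0\preceq V\preceq\sigma,\mbox{ then }V=\tr_E[(I\otimes W)\psi\psi^*]\mbox{ for some }0\preceq W\preceq I.
\end{equation}
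Indeed, view $\psi$ as a matrix $\Psi$ with $\Psi\Psi^*=\sigma$. Write $V^{1/2}=\Psi\Gamma$ by Douglas' lemma, and let $W$ be the transpose of $\Gamma\Gamma^*$.

Let $\Omega$ be the maximally entangled state on two copies of the head. The next statement is a standard fact about quantum strategies \cite{GW,CDP}. We include its short proof in Section~\ref{sec:teleport}.

\begin{proposition}\label{prop:parallel}
Fix a controller for $j$ passes, and let $\sH$ be the space of $j$ pairs of copies of the head. There is a completely positive map $\Lambda$, from matrices on $\sH$ to matrices on the output space, with the following property.

Suppose that pass $i$ applies a channel $\sL_i$ to the head and to an extra system $E$, which starts in a state $\rho$ and which the controller never touches. Then the final state of the output and $E$ is $(\Lambda\otimes\id_E)(J)$. Here $J$ is obtained from $\Omega^{\otimes j}\otimes\rho$ by applying $\sL_1,\dots,\sL_j$ in this order, with $\sL_i$ acting on $E$ and on the first half of the $i$-th pair.
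\end{proposition}

\subsection{Averages over affine subspaces}

For an affine subspace $u\subset\F_2^n$, let $u^\perp$ be the space of all $a$ such that $\ip{a}{\cdot}$ is constant on $u$. Its dimension is the codimension of $u$. If $F$ is positive semidefinite and $u$ has codimension at most $k$, then
\begin{equation}\label{eq:restrict}
F[u]\preceq2^k\,\E_xF(x).
\end{equation}

Now let $F$ be Hermitian. If $h$ is an affine hyperplane of an affine subspace $v$, put $\Delta(v,h)=F[h]-F[v]$. We will use two identities, in which $h$ ranges over hyperplanes of $v$:
\begin{equation}\label{eq:inversion}
F[u]-F[v]=\sum_{h\supset u}\Delta(v,h)\qquad\mbox{for every affine subspace }u\subset v,
\end{equation}
\begin{equation}\label{eq:parseval}
\sum_h\Delta(v,h)^2=2\,(F^2)[v]-2\,F[v]^2.
\end{equation}
To check them, identify $v$ with a vector space. For $h=\{x:\ip{a}{x}=b\}$ with $a\ne0$, we have $\Delta(v,h)=(-1)^b\,\E_{x\in v}(-1)^{\ip{a}{x}}F(x)$. So (\ref{eq:inversion}) is the Fourier expansion of the uniform density on $u$, and (\ref{eq:parseval}) is Parseval's identity.

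\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[of Theorem~\ref{thm:main}]
We fix the parameters
$$k=\lceil8qS/n\rceil+1,\qquad K=21\cdot4^k,\qquad\delta=2^{-n/8},\qquad d=4^{qS}.$$
Then $K\le2^{9+16qS/n}$, and the hypotheses give
\begin{equation}\label{eq:budget}
q(2k+9+2\log T)\le\frac{16q^2S}{n}+13q+2q\log T\le\frac{n}{16}.
\end{equation}
We also record that $n\ge1000$ and
\begin{equation}\label{eq:params}
7k+13+3\log T\le n/4,\qquad d^2\le2^{(k-1)n/2}.
\end{equation}

The analytic part of the proof is the following statement about a single pass.

\begin{lemma}\label{lem:main}
Let $\Phi_{t,z}$ be channels on a space of dimension at most $d$. Let $\sigma_0$ be a state, and let $0\preceq A_T(x)\preceq dI$ for $x\in\F_2^n$. For $1\le t\le T$, define
$$\sigma_t=\E_z\Phi_{t,z}(\sigma_{t-1}),\qquad A_{t-1}(x)=\E_a\Phi^*_{t,(a,\ip{a}{x})}(A_t(x)),$$
where $z$ and $a$ are uniform. Suppose that for each $1\le t<T$ there are $R_t\succeq0$ and $B_t(x)\succeq0$ with
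$$A_t(x)\preceq R_t+B_t(x),\qquad\tr(\sigma_tR_t)\le K,\qquad\E_x\tr(\sigma_tB_t(x))\le\eps.$$
Then
$$\E_x\tr(\sigma_0A_0(x))\le K\,\E_x\tr(\sigma_TA_T(x))+10KT^2(\delta+\eps).$$
\end{lemma}

We postpone its proof and first deduce the theorem. Let $\eps_0=0$ and $\eps_j=10KT^2(\delta+\eps_{j-1})$. We show by induction on $0\le j\le q$ that every $j$-pass learner with $S$ qubits satisfies
\begin{equation}\label{eq:induction}
\E_x\tr(W(x)\omega_x)\le K\,\E_x\tr(W(x)\omega_\nul)+\eps_j
\end{equation}
for all families $0\preceq W(x)\preceq I$. This statement includes streams shorter than $T$, since they can be padded with identity channels. The case $j=0$ is trivial, because then $\omega_x=\omega_\nul$.

Let $j\ge1$. Take $\sH$ and $\Lambda$ from Proposition~\ref{prop:parallel}, and put
$$\Phi_{t,z}=\bigotimes_{i=1}^j(\sN_{i,t,z}\otimes\id),\qquad\sigma_0=\Omega^{\otimes j},\qquad A_T(x)=\Lambda^*(W(x)).$$
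In the notation of Lemma~\ref{lem:main}, the proposition says that
$$\tr(W(x)\omega_x)=\tr(\sigma_0A_0(x))\quad\mbox{and}\quad\tr(W(x)\omega_\nul)=\tr(\sigma_TA_T(x)).$$

Let $C=\Lambda^*(I)$, so that $0\preceq A_T(x)\preceq C$. If every pass replaces the head by the maximally mixed state, then $J=I/\dim\sH$, and the output has trace one. Hence $\tr(C)=\dim\sH\le d$, and in particular $A_T(x)\preceq dI$.

We may assume that $\sigma_1,\dots,\sigma_T$ are invertible. Indeed, this is true once each $\sN_{i,t,z}$ is mixed with a small multiple of the completely depolarizing channel, and both sides of (\ref{eq:induction}) are continuous in the channels.

We now evolve $C$ backwards in two ways. Starting from $C_T(x)=C_T^\nul=C$, let
$$C_{t-1}(x)=\E_a\Phi^*_{t,(a,\ip{a}{x})}(C_t(x)),\qquad C^\nul_{t-1}=\E_z\Phi^*_{t,z}(C_t^\nul).$$
Then $A_t(x)\preceq C_t(x)$ and $\tr(\sigma_tC_t^\nul)=\tr(\omega_\nul)=1$. The key point is that $C_t(x)$ involves only $j-1$ passes over the last $T-t$ examples. More precisely, we claim that for $1\le t<T$ and any family $0\preceq V(x)\preceq\sigma_t$,
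\begin{equation}\label{eq:causal}
\E_x\tr\left(V(x)\,(C_t(x)-KC_t^\nul)\right)\le\eps_{j-1}.
\end{equation}

To prove this, we run the learner with the first $t$ examples replaced by a purified simulation of null examples. Prepare a register $Y$ in the uniform superposition of all sequences $(z_1,\dots,z_t)$. In pass $i$, replace the first $t$ steps by a unitary dilation of $\sN_{i,t,z_t}\circ\dots\circ\sN_{i,1,z_1}$. This dilation is controlled by $Y$ and uses a fresh register $E_i$ in a pure state. The other $T-t$ steps use genuine examples for the secret $x$. Let $E=Y\otimes E_1\otimes\dots\otimes E_j$.

Applying the $j$ dilations to $\Omega^{\otimes j}$ and the initial state of $E$ produces a pure state $\psi\in\sH\otimes E$, whose marginal on $\sH$ is $\sigma_t$. By Proposition~\ref{prop:parallel}, the final state of $E$ in our experiment is
$$\omega'_x=\tr_\sH[(C_t(x)\otimes I)\psi\psi^*].$$
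If the last $T-t$ examples are null instead, the final state $\omega'_\nul$ is given by the same formula with $C_t^\nul$.

After step $t$ of pass $j$, only trace-preserving operations on other registers remain. They do not change the state of $E$, so we may stop there and output $E$. What is left is a $(j-1)$-pass learner with $S$ qubits for the examples $z_{t+1},\dots,z_T$, whose controller holds $E$ and carries out the simulated steps.

By (\ref{eq:steer}), there are $0\preceq W'(x)\preceq I$ such that
$$\tr(W'(x)\omega'_x)=\tr(V(x)C_t(x)),\qquad\tr(W'(x)\omega'_\nul)=\tr(V(x)C_t^\nul).$$
The induction hypothesis now gives (\ref{eq:causal}).

Let $G(x)$ be the positive part of $\sigma_t^{1/2}(C_t(x)-KC_t^\nul)\sigma_t^{1/2}$, and let $\Pi(x)$ be the projection onto its range. Taking $V(x)=\sigma_t^{1/2}\Pi(x)\sigma_t^{1/2}$ in (\ref{eq:causal}) shows that $\E_x\tr(G(x))\le\eps_{j-1}$. The hypotheses of Lemma~\ref{lem:main} therefore hold with
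$$R_t=KC_t^\nul,\qquad B_t(x)=\sigma_t^{-1/2}G(x)\sigma_t^{-1/2},\qquad\eps=\eps_{j-1}.$$
Its conclusion is (\ref{eq:induction}), and the induction is complete.

Finally, $20KT^2\le2^{2k+9}T^2$. So (\ref{eq:budget}) implies
$$\eps_q\le\delta\,(20KT^2)^q\le2^{-n/16},$$
which proves (\ref{eq:main}). If $\{W(x)\}$ is the measurement that produces the learner's guess, then $\E_x\tr(W(x)\omega_\nul)\le2^{-n}$. The success probability is thus at most $K2^{-n}+2^{-n/16}\le2^{-n/17}$.
\end{proof}

It remains to establish Lemma~\ref{lem:main}. We will bound the averages $A_t[u]$ by backward induction, for all $u$ of codimension at most $k$. Reading an example can raise the codimension by one. Lemma~\ref{lem:count} lets us lower it again, except on a few subspaces that are very hard to reach.

\medskip
\begin{proof}[of Lemma~\ref{lem:main}]
Put
$$\eta=1/T,\qquad\gamma=T\,2^{2k-n},\qquad\mu=\delta/K,\qquad\overline B_t=\E_xB_t(x).$$
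By (\ref{eq:params}) we have $2^{-n}\le\gamma\le1$. Note also that $0\preceq A_t(x)\preceq dI$ for all $t$. For $1\le t<T$, Proposition~\ref{prop:split} provides matrices $0\preceq\widehat A_t(x)\preceq R_t$ with
\begin{equation}\label{eq:hat}
A_t\preceq(1+\eta)\widehat A_t+2TB_t,\qquad\widehat A_t\preceq(1+\eta)A_t+2TB_t.
\end{equation}

Next we define positive semidefinite matrices that do not depend on $x$. Let $N_T=2^k\,\E_xA_T(x)$, and
\begin{eqnarray*}
N'_t&=&\E_z\Phi^*_{t+1,z}(N_{t+1})\qquad(0\le t<T),\\
N_t&=&(1+\eta)^3N'_t+4\mu R_t+10\cdot2^kT\,\overline B_t\qquad(1\le t<T).
\end{eqnarray*}
Since $\tr(\sigma_tN'_t)=\tr(\sigma_{t+1}N_{t+1})$ and $(1+\eta)^T\le e$, we obtain
\begin{equation}\label{eq:traceN}
\tr(\sigma_0N'_0)\le e^3\left(2^k\,\E_x\tr(\sigma_TA_T(x))+4T\delta+10\cdot2^kT^2\eps\right).
\end{equation}

\medskip\noindent{\em The exceptional subspaces.} Let $\sG$ be the set of integer powers of $1+\eta$ that lie in $[\gamma^k,2d]$. Since $\log(1+\eta)\ge\eta$,
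$$1\le|\sG|\le1+T\log(2d/\gamma^k)\le2T(k+1)n.$$
For $1\le t<T$, $0\le i\le k$ and $s\in\sG$, define
\begin{eqnarray*}
Q_{t,i,s}&=&(1+\eta)(2^iN'_t+sI)+2^{k+1}T\,\overline B_t+\mu R_t,\\
F_{t,i,s}(x)&=&(1+\eta)^{-1}\,Q_{t,i,s}^{-1/2}\,\widehat A_t(x)\,Q_{t,i,s}^{-1/2}.
\end{eqnarray*}
Then $0\preceq F_{t,i,s}(x)\preceq\mu^{-1}I$. Let $\sC$ be the set of subspaces of codimension $k$ that are $\frac1{2T}$-critical for at least one $F_{t,i,s}$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:sizeC}
|\sC|+1\le T(k+1)\,|\sG|\,d\left(2^{k+4}T^2\mu^{-2}\right)^k.
\end{equation}

For a linear subspace $U\subset\F_2^n$, let
$$p(U)=\sum_{v\in\sC}\gamma^{\,k-\dim(U\cap v^\perp)}.$$
This function increases with $U$, and $p(u^\perp)\ge1$ whenever $u\in\sC$.

Write $U_a$ for the span of $U$ and $a$. Passing from $U$ to $U_a$ raises $\dim(U\cap v^\perp)$ by at most one, and it can do so only if $a\in U+v^\perp$. When $\dim U\le k$, a uniform $a$ has this property with probability at most $2^{2k-n}=\eta\gamma$. Therefore
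\begin{equation}\label{eq:potential}
\E_a\,p(U_a)\le(1+\eta)\,p(U)\qquad\mbox{if }\dim U\le k.
\end{equation}

\medskip\noindent{\em The backward induction.} Let $\theta_t=d(1+\eta)^{5(T-t)}$. We claim that the following inequalities hold for all $0\le i\le k$. For $1\le t\le T$ and $u$ of codimension at most $k$,
\begin{equation}\label{eq:H}
A_t[u]\preceq2^iN_t+\theta_t\,(p(u^\perp)+\gamma^i)\,I.
\end{equation}
For $0\le t<T$ and $u$ of codimension less than $k$,
\begin{equation}\label{eq:Hprime}
A_t[u]\preceq2^iN'_t+(1+\eta)\theta_{t+1}\,(p(u^\perp)+\gamma^i)\,I.
\end{equation}
The index $i$ is an allowance for examples whose label is already determined by $u$. At time $T$, (\ref{eq:H}) follows from (\ref{eq:restrict}).

We first show that (\ref{eq:H}) at time $t+1$ implies (\ref{eq:Hprime}) at time $t$. The case $i=0$ holds because $A_t\preceq dI$, so let $i\ge1$. Put $U=u^\perp$, abbreviate $\Phi^*_{t+1,(a,b)}$ to $\Phi^*_{a,b}$, and let
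$$X_a=\E_{x\in u}\Phi^*_{a,\ip{a}{x}}(A_{t+1}(x)),\qquad Y_a=\tfrac12\sum_{b\in\F_2}\Phi^*_{a,b}(N_{t+1}).$$
Thus $\E_aX_a=A_t[u]$ and $\E_aY_a=N'_t$.

If $a\notin U$, the equations $\ip{a}{x}=b$ cut $u$ into two halves of codimension at most $k$. Applying (\ref{eq:H}) to each half gives
$$X_a\preceq2^iY_a+\theta_{t+1}(p(U_a)+\gamma^i)I.$$
If $a\in U$, then $\ip{a}{x}$ has a constant value $b$ on $u$, and $U_a=U$. We apply (\ref{eq:H}) to $u$ with index $i-1$, and use $\Phi^*_{a,b}(N_{t+1})\preceq2Y_a$. This gives
$$X_a\preceq2^iY_a+\theta_{t+1}(p(U_a)+\gamma^{i-1})I.$$
The second case has probability at most $2^{k-n}\le\eta\gamma$. Averaging over $a$ and using (\ref{eq:potential}), we get (\ref{eq:Hprime}).

We now show that (\ref{eq:Hprime}) at a time $t\ge1$ implies (\ref{eq:H}) at the same time. This is immediate for codimension less than $k$, so let $u$ have codimension $k$. Put
$$s_0=(1+\eta)\theta_{t+1}(p(u^\perp)+\gamma^i).$$
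If $s_0\ge d$, then (\ref{eq:H}) follows from $A_t\preceq dI$. Otherwise $p(u^\perp)<1$, so $u\notin\sC$. In that case $\gamma^k\le s_0<d$, and we can choose $s\in\sG$ with $s_0\le s\le(1+\eta)s_0$. Write $Q=Q_{t,i,s}$ and $F=F_{t,i,s}$.

Let $v$ be an affine subspace that strictly contains $u$. Then $p(v^\perp)\le p(u^\perp)$, so (\ref{eq:hat}), (\ref{eq:Hprime}) and (\ref{eq:restrict}) give
$$\widehat A_t[v]\preceq(1+\eta)(2^iN'_t+sI)+2^{k+1}T\,\overline B_t\preceq Q.$$
Hence $\|F[v]\|\le(1+\eta)^{-1}\le1-\frac1{2T}$ for all such $v$. Since $u$ is not critical for $F$, it follows that $\|F[u]\|\le1$. In other words, $\widehat A_t[u]\preceq(1+\eta)Q$. Using (\ref{eq:hat}) and (\ref{eq:restrict}) once more,
\begin{eqnarray*}
A_t[u]&\preceq&(1+\eta)^2Q+2^{k+1}T\,\overline B_t\\
&\preceq&(1+\eta)^3(2^iN'_t+sI)+4\mu R_t+10\cdot2^kT\,\overline B_t\\
&\preceq&2^iN_t+(1+\eta)^4s_0I.
\end{eqnarray*}
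This is (\ref{eq:H}), and the claim is proven.

\medskip\noindent{\em Conclusion.} Take $t=0$, $i=k$ and $u=\F_2^n$ in (\ref{eq:Hprime}). We obtain
$$\E_x\tr(\sigma_0A_0(x))\le2^k\,\tr(\sigma_0N'_0)+e^5d\,(|\sC|+1)\gamma^k.$$
By (\ref{eq:traceN}) and $e^3<21$, the first term is at most
$$K\,\E_x\tr(\sigma_TA_T(x))+2KT\delta+10KT^2\eps.$$
For the second term, $K^2\le2^{4k+9}$ and (\ref{eq:params}) give
$$2^{k+4}T^2\mu^{-2}\gamma\le2^{7k+13}\,T^3\,2^{-3n/4}\le2^{-n/2}.$$
We combine this with (\ref{eq:sizeC}), the bound on $d^2$ in (\ref{eq:params}), and $k+1\le n/28$:
$$e^5d\,(|\sC|+1)\gamma^k\le2e^5T^2(k+1)^2n\,d^2\,2^{-kn/2}\le T^2n^3\,2^{-n/2}\le T^2\delta.$$
Adding the two estimates proves the lemma.
\end{proof}

\subsection{Remarks on the reduction to one pass}\label{sec:remarks}

Proposition~\ref{prop:parallel} turns $q$ passes into one pass with $2qS$ qubits, so one might hope to quote a one-pass theorem directly. However, $\Lambda$ is not a channel. It postselects on an event of probability $4^{-qS}$, and so it multiplies an additive error of $2^{-cn}$ by as much as $4^{qS}$. The difficulty is real: a one-pass learner that may postselect can simply guess $x$ and check it against $2n$ examples.

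Some use of the order of the passes is therefore unavoidable, and ours is (\ref{eq:causal}). Postselection costs only the factor $d$ in Lemma~\ref{lem:main}. That factor, and the one from Lemma~\ref{lem:count}, are absorbed by $\gamma^k$ once $k$ is a large multiple of $qS/n$.

The induction multiplies the error by about $KT^2$ in each pass, and it starts from an error of size $2^{-\Theta(n)}$. This forces $qk=O(n)$ and $q\log T=O(n)$, which are the restrictions in Theorem~\ref{thm:main}. To match \cite{Passes} by this route, one would need the errors of different passes to add rather than multiply.

\section{Counting critical subspaces}\label{sec:count}

We turn to Lemma~\ref{lem:count}.

\medskip
\begin{proof}[of Lemma~\ref{lem:count}]
A {\em chain} is a sequence $c=(v_0,\dots,v_k)$ in which $v_0=\F_2^n$ and each $v_i$ is an affine hyperplane of $v_{i-1}$. Call it {\em low} if $\|F[v_i]\|\le1-\kappa$ for all $i<k$. For $r=(r_1,\dots,r_k)\in\{0,1,2,\dots\}^k$, put $|r|=\sum_ir_i$ and
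$$P_r(c)=F[v_0]^{r_1}\Delta(v_0,v_1)\,F[v_1]^{r_2}\Delta(v_1,v_2)\cdots F[v_{k-1}]^{r_k}\Delta(v_{k-1},v_k).$$
We will bound the quantity $f(c)=\sum_r\|P_r(c)\|_2$ from above and from below.

For the upper bound, suppose that $\|F[v]\|\le1-\kappa$. By (\ref{eq:parseval}), for any $m\times m$ matrix $X$ and any integer $\ell\ge0$,
\begin{eqnarray*}
\sum_h\|XF[v]^\ell\Delta(v,h)\|_2^2&=&\tr\Big(XF[v]^\ell\Big(\sum_h\Delta(v,h)^2\Big)F[v]^\ell X^*\Big)\\
&\le&2M^2(1-\kappa)^{2\ell}\,\|X\|_2^2.
\end{eqnarray*}
We use this to sum over $v_k$, then over $v_{k-1}$, and so on. The dimension enters only at the end, through $\|I\|_2^2=m$. The result is
$$\sum_{c\ {\rm low}}\|P_r(c)\|_2^2\le m\,(2M^2)^k(1-\kappa)^{2|r|}.$$
Since $\sum_r(1-\kappa)^{|r|}=\kappa^{-k}$, Minkowski's inequality yields
\begin{equation}\label{eq:upper}
\sum_{c\ {\rm low}}f(c)^2\le m\,(2M^2/\kappa^2)^k.
\end{equation}

For the lower bound, let $u$ be critical of codimension $k$. Every chain that ends at $u$ is low. Let $\xi$ be a unit eigenvector of $F[u]$ for the eigenvalue $\lambda=\|F[u]\|>1$. For every $v$ that strictly contains $u$, (\ref{eq:inversion}) gives
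$$(\lambda I-F[v])\,\xi=(F[u]-F[v])\,\xi=\sum_{h\supset u}\Delta(v,h)\,\xi.$$
As $\|F[v]\|<\lambda$, we may invert the matrix on the left:
$$\xi=\sum_{h\supset u}\ \sum_{\ell\ge0}\lambda^{-\ell-1}F[v]^\ell\Delta(v,h)\,\xi.$$
Start with $v=v_0$. In each term, expand the vector $\xi$ on the right again, now with $v=h$. After $k$ rounds we reach
$$\xi=\sum_{c\,:\,v_k=u}\ \sum_r\lambda^{-|r|-k}P_r(c)\,\xi.$$
Taking norms and using $\lambda>1$, we see that $\sum_{c\,:\,v_k=u}f(c)\ge1$.

The number of chains that end at $u$ is $\prod_{i=1}^k(2^i-1)\le2^{k(k+1)/2}$. So one of them satisfies $f(c)^2\ge2^{-k(k+1)}$. Different subspaces $u$ give different chains, and the lemma follows from (\ref{eq:upper}).
\end{proof}

\section{Proof of the parallel representation}\label{sec:teleport}

For completeness we prove Proposition~\ref{prop:parallel}. Let $D=2^S$, and write $\Omega=|\phi\rangle\langle\phi|$ with $|\phi\rangle=D^{-1/2}\sum_\ell|\ell\rangle|\ell\rangle$. Let $H$ be the head, and let $H',H''$ be two further copies in the state $\Omega$. For each basis vector $|\ell\rangle$,
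$$D\,\langle\phi|_{HH''}\big(|\ell\rangle_H\otimes|\phi\rangle_{H'H''}\big)=|\ell\rangle_{H'}.$$
So the completely positive map $X\mapsto D^2\langle\phi|_{HH''}X|\phi\rangle_{HH''}$ transfers the contents of $H$ to $H'$. It preserves any entanglement with other registers.

Insert such a transfer just before each pass $i$, using a fresh pair $H'_i,H''_i$, and continue with $H'_i$ as the head. This does not change the final state. Now $\sL_i$ acts only on $H'_i$ and $E$. The only earlier operations that touch these registers are the preparation of the $i$-th pair and $\sL_1,\dots,\sL_{i-1}$. We may therefore prepare all the pairs and apply $\sL_1,\dots,\sL_j$ at the very beginning, which produces the state $J$.

The remaining operations are the controller's preparation and channels, together with the $j$ transfers. They are completely positive, they do not act on $E$, and they do not depend on the $\sL_i$. Their composition is the map $\Lambda$.\quad$\Box$

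\begin{thebibliography}{99}

\bibitem{AW} R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. {\em IEEE Trans. Inform. Theory} 48 (2002), 569--579.

\bibitem{CDP} G. Chiribella, G. M. D'Ariano and P. Perinotti. Theoretical framework for quantum networks. {\em Phys. Rev. A} 80 (2009), 022339.

\bibitem{Douglas} R. G. Douglas. On majorization, factorization, and range inclusion of operators on Hilbert space. {\em Proc. Amer. Math. Soc.} 17 (1966), 413--415.

\bibitem{GRT} S. Garg, R. Raz and A. Tal. Time-space lower bounds for two-pass learning. In {\em Proc. CCC}, 2019.

\bibitem{GW} G. Gutoski and J. Watrous. Toward a general theory of quantum games. In {\em Proc. STOC}, 2007.

\bibitem{LRZ} Q. Liu, R. Raz and W. Zhan. Memory-sample lower bounds for learning with classical-quantum hybrid memory. In {\em Proc. STOC}, 2023. arXiv:2303.00209.

\bibitem{LTWY} X. Lyu, A. Tal, H. Wu and J. Yang. Tight time-space lower bounds for constant-pass learning. In {\em Proc. FOCS}, 2023. arXiv:2310.08070.

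\bibitem{Oli} R. I. Oliveira. Sums of random Hermitian matrices and an inequality by Rudelson. {\em Electron. Commun. Probab.} 15 (2010), 203--212.

\bibitem{Raz} R. Raz. Fast learning requires good memory: a time-space lower bound for parity learning. {\em J. ACM} 66 (2019).

\bibitem{SVW} J. Steinhardt, G. Valiant and S. Wager. Memory, communication, and statistical queries. In {\em Proc. COLT}, 2016.

\bibitem{OnePass} {\em Fast learning requires good memory, even quantum memory: a tight time-space lower bound for parity learning.} arXiv:2612.45339.

\bibitem{Passes} {\em Parity learning beyond constant passes.} arXiv:2612.46031.

\end{thebibliography}

\end{document}
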